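\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\eps}{\epsilon}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Pinned distances in the plane]{On the pinned Falconer distance problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every compact planar set of Hausdorff dimension greater than $6/5$ contains a point whose pinned distance set has positive Lebesgue measure. This improves the threshold $5/4$ of Guth, Iosevich, Ou and Wang.
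\end{abstract}

\maketitle

\section{Introduction}

Given $E\subset\RR^2$ and $x\in\RR^2$, write
$$\Delta_x(E)=\{|x-y|:y\in E\},\qquad \Delta(E)=\bigcup_{x\in E}\Delta_x(E).$$
Falconer \cite{F} showed that $\Delta(E)$ has positive Lebesgue measure when $E$ is compact and $\dimH E>3/2$, and conjectured that $\dimH E>1$ is enough. Wolff \cite{W} reached $4/3$. The pinned problem asks for a single $x\in E$ with $|\Delta_x(E)|>0$. Here the threshold $3/2$ is due to Peres and Schlag \cite{PS}, $4/3$ to Liu \cite{Liu19}, and $5/4$ to Guth, Iosevich, Ou and Wang \cite{GIOW}.

A recent preprint of OpenAI \cite{OAI} proves Falconer's conjecture for $\Delta(E)$; see also \cite{BIY,ILLLR}. That theorem does not provide a pin. For the pinned problem, Liu \cite{Liu26} reached the threshold $1$ when the Hausdorff and packing dimensions of $E$ agree, and Gan, Liu and Wu \cite{GLW} went below $5/4$ when the packing dimension is less than $2$. For general sets, $5/4$ is the best threshold we know of in the literature. We lower it.

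\begin{theorem}\label{main}
Let $E\subset\RR^2$ be compact with $\dimH E>6/5$. Then $|\Delta_x(E)|>0$ for some $x\in E$.
\end{theorem}

The expected threshold is $1$, and we do not reach it.

\subsection{Exceptional pins}

The proof allows the pins to come from a second set.

\begin{theorem}\label{exc}
Let $E\subset\RR^2$ be compact with $s=\dimH E>1$. Then
$$\dimH\{x\in\RR^2:|\Delta_x(E)|=0\}\le\max\Big\{6-4s,\ 4-\frac{7s}{3},\ 1\Big\}.$$
\end{theorem}

The right side is less than $s$ when $s>6/5$, so Theorem \ref{main} follows. For comparison, Liu \cite{Liu20} obtained the bound $\max\{5-3s,2-s\}$ for the smaller set of pins with $\dimH\Delta_x(E)<1$. Theorem \ref{exc} is stronger for $1<s<4/3$. We deduce it from a statement about measures.

\begin{theorem}\label{meas}
Let $\mu,\nu$ be probability measures on $\RR^2$ with disjoint compact supports, such that $\mu(B(y,r))\lesssim r^{1+u}$ and $\nu(B(x,r))\lesssim r^{1+v}$ for all balls. Suppose that $0<u,v\le1$ and
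\begin{equation}\label{uv}
4u+v>1,\qquad 7u+3v>2 .
\end{equation}
Then for $\nu$-almost every $x$, the image of $\mu$ under $y\mapsto|x-y|$ is absolutely continuous.
\end{theorem}

The set in Theorem \ref{exc} is Borel, since $x\mapsto|\Delta_x(E)|$ is upper semicontinuous. If its dimension were too large, Frostman's lemma would give a measure $\nu$ on it and a measure $\mu$ on $E$ satisfying \eqref{uv}. Restricting them to disjoint compact sets would contradict Theorem \ref{meas}.

\subsection{The main obstacle}

This subsection is informal. The arguments of \cite{GIOW,GLW} treat one circle in frequency space at a time, and their weighted estimates make no use of the positivity of $\mu$. They lose the most when, at scale $R^{-1}$, both measures consist of $R^{1+u}$ well-spaced points.

In this case, cut $\mu$ into squares of side $R^{-a}$, with $a$ slightly less than $u$. It is enough to show that the pinned distance density of a typical square is small at frequency $R$. Expanding the $L^2$ norm of that part of the density gives a sum over pairs $y,y'$ in the square. Each term measures the oscillation of $\nu$ across the perpendicular bisector of $y$ and $y'$. We apply Cauchy--Schwarz in the space of lines. The pins contribute $R^{-2u}$, and the pairs contribute a normalized \emph{bisector energy} $R^e$, which counts two pairs sharing a bisector. We need $e<2u$.

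Three of the four points determine the last one. This gives $e\le1-2a$ and recovers $u>1/4$. We prove
$$e\le\max\{1-3a,\ \tfrac23(1-2a)\},$$
which gives $u>1/5$. There are two sources of gain. Two distant pairs with a common bisector form an isosceles trapezoid, and trapezoids can be counted one scale at a time. Also, the energy is a count, so we can bound it at a coarser resolution, where a Fourier estimate is efficient. In general a combination of the two is needed.

Bisectors have a long history in the discrete problem \cite{Sz}. Their energy was introduced by Lund, Sheffer and de Zeeuw \cite{LSZ}, and it was applied to pinned distances over finite fields in \cite{HLR,MPPRS}. Lowering the resolution by positivity before using Fourier analysis is an idea from Guth, Solomon and Wang \cite{GSW}, and it is central to \cite{OAI}. We take the use of branching profiles and good directions from Keleti and Shmerkin \cite{KS}. The removal of bad directions in $L^1$ comes from \cite{GIOW}, and Section \ref{sec:inflate} is a version of the ball inflation in \cite{Liu26,GLW}.

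Section \ref{sec:setup} reduces Theorem \ref{meas} to two propositions and a lemma about Lipschitz functions. Section \ref{sec:inflate} proves the first proposition. Section \ref{sec:energy} contains the bisector estimate, which Section \ref{sec:second} uses to prove the second proposition. Section \ref{sec:level} proves the lemma.

\section{Setup and outline of the main estimates}\label{sec:setup}

We may assume that $\mu$ and $\nu$ are supported in $[0,1)^2$. Constants may depend on the distance between their supports. Put $D_x(y)=|x-y|^2$, and let $R$ range over powers of $2$. Fix a real even Schwartz function $\psi$ with $\hat\psi$ supported in $\{1/2\le|r|\le2\}$ and $\sum_{R\ge1}\hat\psi(r/R)=1$ for $|r|\ge1$. Put $\psi_R=R\psi(R\,\cdot)$ and
$$I_R(X,Y)=\int_X\|\psi_R*(D_x)_*(\mu|_Y)\|_{L^1}\,d\nu(x).$$
We will show that for some $c>0$,
\begin{equation}\label{decay}
I_R(\RR^2,\RR^2)\lesssim R^{-c}.
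\end{equation}
Then for $\nu$-almost every $x$ the Littlewood--Paley series of $(D_x)_*\mu$ converges in $L^1$, which proves Theorem \ref{meas}. From now on we suppose that \eqref{decay} fails for every $c>0$.

\subsection{Profiles}

For $0\le p\le1$, let $\DD_p$ be the dyadic squares with side in $(R^{-p}/2,R^{-p}]$, and let $\DD_p(Z)$ be those that meet $Z$.

\begin{lemma}\label{profiles}
There are a sequence $R\to\infty$, Borel sets $X\subset\supp\nu$ and $Y\subset\supp\mu$ depending on $R$, and $1$-Lipschitz functions $g,h$ on $[0,1]$ independent of $R$, with the following properties. First, $I_R(X,Y)\ge R^{-o(1)}$. Second, $g(0)=h(0)=0$, $g(p)\ge up$ and $h(p)\ge vp$. Third, uniformly in $p$,
$$\mu(Q)=R^{-p-g(p)+o(1)}\ \ (Q\in\DD_p(Y)),\qquad \nu(Q)=R^{-p-h(p)+o(1)}\ \ (Q\in\DD_p(X)).$$
\end{lemma}

\begin{proof}
Take a sequence along which $I_R(\RR^2,\RR^2)\ge R^{-1/(2N)}$, where $N=N(R)$ is an integer tending to infinity with $N\le\log\log R$. Let $Q_i(y)\in\DD_{i/N}$ contain $y$. Discard $y$ if
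$$\mu(Q_j(y))\le R^{-(1+2(j-i))/N}\mu(Q_i(y))\quad\text{for some }0\le i<j\le N.$$
This removes mass $O(N^2R^{-1/N})$. Sort the remaining points by the numbers $N^{-1}\lfloor-N\log_R\mu(Q_i(y))\rfloor$, $0\le i\le N$. There are $R^{o(1)}$ classes. Do the same for $\nu$. Since $\|\psi_R\|_1\lesssim1$, some pair of classes has $I_R(X,Y)\ge R^{-o(1)}$. As functions of $i/N$, the numbers attached to $Y$ converge uniformly along a subsequence to a nondecreasing $2$-Lipschitz function $f$ with $f(0)=0$ and $f(p)\ge(1+u)p$. Put $g(p)=f(p)-p$, and define $h$ in the same way.
\end{proof}

We keep the notation $f(p)=p+g(p)$. For $p\le q$, a square of $\DD_p$ contains at most $R^{f(q)-f(p)+o(1)}$ squares of $\DD_q(Y)$, and similarly for $X$. We use this without comment. For any function we write $g[p,q]=\min_{[p,q]}g$.

A small $\eps>0$ will be chosen last. We write $A\lessapprox B$ if $A\le R^{C\eps}B$ for large $R$, where $C$ may depend on parameters chosen earlier but not on $\eps$. We write $A\approx B$ if $A\lessapprox B\lessapprox A$. A term is \emph{negligible} if it is $O(R^{-N})$ for every $N$. Such terms are omitted from displayed estimates.

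\subsection{Good directions}

A direction $n$ is \emph{good} for $y\in Y$ if the following holds for all $0\le p\le q\le1$ with $R^p,R^q$ powers of $2$: both $4R^{-p}\times4R^{-q}$ rectangles centered at $y$ with a side parallel to $n$ meet at most $R^{g(q)-g[p,q]+\eps}$ squares of $\DD_q(Y)$. Good directions for $x\in X$ are defined using $X$ and $h$. Let $\GG$ be the set of $(x,y)\in X\times Y$ such that the direction of $x-y$ is good for both points.

We need Orponen's theorem \cite{O}, in the form stated in \cite[Section 3]{GIOW}. Let $P_x(y)=(y-x)/|y-x|$. If $\mu,\nu$ have disjoint compact supports and Frostman exponents greater than $1$, then $\int\|(P_x)_*\mu\|_{L^r(S^1)}^r\,d\nu(x)<\infty$ for some $r>1$.

\begin{lemma}\label{good}
(a) For some $c>0$, $(\nu\times\mu)((X\times Y)\setminus\GG)\lesssim R^{-c\eps}$.

(b) Let $0\le p\le q\le1$. Suppose that a rectangle with sides $\lessapprox R^{-p}$ and $\lessapprox R^{-q}$ contains a point of $Y$ having a good direction within angle $\lessapprox R^{p-q}$ of one of the sides. Then the rectangle meets $\lessapprox R^{g(q)-g[p,q]}$ squares of $\DD_q(Y)$. The same holds for $X$ and $h$.
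\end{lemma}

\begin{proof}
A square of $\DD_q$ at distance about $R^{-r}$ from $y$ meets a rectangle in the definition for a set of directions of measure $O(R^{r-q})$. There are at most $R^{f(q)-f(r)+o(1)}$ such squares in $\DD_q(Y)$. Summing over dyadic distances, the average count is at most $R^{g(q)-g[p,q]+o(1)}$. So the bad directions at each point have measure at most $R^{-\eps+o(1)}$. H\"older's inequality and Orponen's theorem, applied in both orders, give (a).

The rectangle in (b) lies inside one of the rectangles in the definition, with $p$ and $q$ decreased by $O(\eps)$. This changes the count by a factor $\lessapprox1$.
\end{proof}

\subsection{The main estimates}

For a pair $y,y'$ we always write
$$\bar y=(y+y')/2,\qquad z=y-y'.$$
With $\kappa_R=\psi_R*\psi_R$, define for a measure $\lambda$
\begin{equation}\label{defF}
F[\lambda](x)=\|\psi_R*(D_x)_*\lambda\|_2^2=\iint\kappa_R\big(2(\bar y-x)\cdot z\big)\,d\lambda(y)\,d\lambda(y').
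\end{equation}
As a function of $x$, the integrand has Fourier support in $\{2rz:R/2\le|r|\le2R\}$.

Let $0<a<1/2$. Fix a family $\TT$ of $O(R^{2a})$ tubes of dimensions $10R^{-a}\times10$, whose axes are $\gtrsim R^{-a}$ separated, such that any two squares of $\DD_a$ in $[0,1)^2$ lie in a common tube. Let $X_T$ consist of the points of $X\cap T$ that have a good direction within $R^{\eps-a}$ of the axis of $T$. Define $Y_T$ likewise. Writing $KQ$ for the concentric dilate of $Q$, put
$$d\nu_T=R^{1-a-h(1-a)}\sum_{Q\in\DD_{1-a}(X_T)}1_{R^\eps Q}\,dx,\qquad
\JJ(a)=\sum_{T\in\TT}\sum_{B\in\DD_a}\int F[\mu|_{Y_T\cap B}]\,d\nu_T .$$
We also put $\JJ(1)=R^{-u}$.

A sequence $0<a_0<\dots<a_n\le1$, with $n\ge0$, is \emph{admissible} if $a_j\le2a_{j-1}$ for each $j\ge1$. Its \emph{cost} is
$$g(a_0)+\sum_{j=1}^n\big(h(1-a_j)-h[1-a_j,1-a_{j-1}]\big).$$
Let $\Lambda(a)$ be the infimum of the costs of admissible sequences ending at $a$.

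\begin{proposition}\label{first}
Let $a=1$ or $0<a<1/2$, and fix an admissible sequence ending at $a$, of cost $\Lambda_0$. Then for some $c,C>0$ and all large $R$,
$$I_R(X,Y)\le R^{-c\eps}+R^{C\eps}\big(R^{\Lambda_0}\JJ(a)\big)^{1/2}.$$
\end{proposition}

\begin{proposition}\label{second}
Let $0<w\le a<1/2$. Suppose that $g>w$ on $(a,1]$ and
\begin{equation}\label{crit}
h(1-a)=h[1-2a,1-a]>e_0:=\max\Big\{1-2a-w,\ \frac23(1-a-w)\Big\}.
\end{equation}
Then $\JJ(a)\lessapprox R^{-w-c_1}$ for some $c_1>0$ independent of $\eps$.
\end{proposition}

\begin{lemma}\label{level}
If \eqref{uv} holds and $\Lambda(1)\ge u$, then there are $w,a$ satisfying the hypotheses of Proposition \ref{second} with $\Lambda(a)=w$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{meas} from these three statements]
If $\Lambda(1)<u$, apply Proposition \ref{first} to a sequence ending at $1$ of cost less than $u$. Otherwise take $w,a$ from Lemma \ref{level}, and apply both propositions with a sequence ending at $a$ of cost less than $w+c_1/2$. In either case, for small $\eps$, $I_R(X,Y)$ is bounded by a fixed negative power of $R$. This contradicts Lemma \ref{profiles}.
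\end{proof}

\section{Proof of Proposition \ref{first}}\label{sec:inflate}

Let $c_0$ be one tenth of the distance between the supports. For $B\in\DD_b(Y)$, fix a point $y_B\in Y\cap B$.

\begin{lemma}\label{const}
Let $0<b\le b'\le\min(2b,1)$, and let $\lambda$ be a measure of mass at most $1$ on $B\in\DD_b(Y)$. Let $\dist(x_0,X)\le c_0$. Let $\Pi(x_0)$ be the rectangle centered at $x_0$, of width $c_0R^{b-1}$ and length $c_0R^{b'-1}$, that points toward $y_B$. Then
$$F[\lambda](x_0)\lessapprox|\Pi(x_0)|^{-1}\int_{\Pi(x_0)}F[\lambda].$$
\end{lemma}

\begin{proof}
In \eqref{defF}, discard the pairs with $|(\bar y-x)\cdot z|>R^{\eps-1}$ for all $x\in\Pi(x_0)$. The effect on $\Pi(x_0)$ is negligible. For $x\in\Pi(x_0)$, the vector $\bar y-x$ makes an angle $O(R^{-b}+R^{b-1})$ with the long axis $n$. So the remaining pairs satisfy $|z\cdot n|\lesssim R^{\eps-1}+R^{-2b}\lesssim R^{\eps-b'}$.

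The remaining function is $O(R)$, and its Fourier support lies in a box of size $R^{1-b+2\eps}$ across $n$ and $R^{1-b'+2\eps}$ along $n$. It is therefore reproduced by a Schwartz kernel that is $\lessapprox|\Pi(x_0)|^{-1}$ and has negligible mass outside $\Pi(x_0)-x_0$.
\end{proof}

Put $p_j=1-a_j$. Call $(Q,B)\in\DD_{p_j}\times\DD_{a_j}$ \emph{active} if $Q\times B$ meets $\GG$. We define measures $\lambda_j(Q,B)$ by downward induction on $j$. They vanish on inactive pairs.

Let $(Q,B)$ be active with $j=n$. If $a=1$, put $\lambda_n(Q,B)=\mu|_{Y\cap B}$. If $a<1/2$, choose $T\in\TT$ containing $Q$ and $B$, and put $\lambda_n(Q,B)=\mu|_{Y_T\cap B}$. For an active pair $(Q',B)$ at stage $j-1$, let $Q\in\DD_{p_j}$ contain $Q'$, and put
$$\lambda_{j-1}(Q',B)=\sum_{B'\in\DD_{a_j},\,B'\subset B}\lambda_j(Q,B').$$
Finally set
$$J_j=R^{p_j-h(p_j)}\sum_{Q,B}\int_{4^{j+1}Q}F[\lambda_j(Q,B)]\,dx .$$

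For $x\in X\cap Q$ with $Q\in\DD_{p_0}$, let $\lambda^x=\sum_B\lambda_0(Q,B)$. This is the restriction of $\mu$ to a subset of $Y$ that contains every $y$ with $(x,y)\in\GG$. By Lemma \ref{good}(a), replacing $\mu|_Y$ by $\lambda^x$ changes $I_R(X,Y)$ by $O(R^{-c\eps})$. There are $\lessapprox R^{f(a_0)}$ squares $B$, and $\psi_R*(D_x)_*\lambda_0(Q,B)$ has negligible mass outside an interval of length $\lessapprox R^{-a_0}$. Cauchy--Schwarz and Lemma \ref{const} with $b=b'=a_0$ give
\begin{equation}\label{start}
\Big(\int_X\|\psi_R*(D_x)_*\lambda^x\|_1\,d\nu(x)\Big)^2\lessapprox R^{g(a_0)}J_0 .
\end{equation}

We next claim that
\begin{equation}\label{step}
J_{j-1}\lessapprox R^{h(p_j)-h[p_j,p_{j-1}]}J_j .
\end{equation}
Fix $Q\in\DD_{p_j}$ and $B\in\DD_{a_{j-1}}$. All active pairs $(Q',B)$ with $Q'\subset Q$ carry the same measure $\lambda$. Apply Lemma \ref{const} with $(b,b')=(a_{j-1},a_j)$ at each $x_0\in4^jQ'$.

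Suppose that a point $x_1$ lies in one of the rectangles $\Pi(x_0)$ arising from $Q'$. Then $Q'$ lies in an $O(R^{-p_j})\times O(R^{-p_{j-1}})$ rectangle centered at $x_1$ and pointing toward $y_B$. Since $(Q',B)$ is active, $Q'$ contains a point of $X$ with a good direction within $O(R^{-a_{j-1}}+R^{-p_{j-1}})\lesssim R^{p_j-p_{j-1}}$ of that axis. By Lemma \ref{good}(b), there are $\lessapprox R^{h(p_{j-1})-h[p_j,p_{j-1}]}$ such $Q'$ for each $x_1$. Hence
$$\sum_{Q'}\int_{4^jQ'}F[\lambda]\lessapprox R^{p_j-p_{j-1}+h(p_{j-1})-h[p_j,p_{j-1}]}\int\chi_QF[\lambda],$$
where $\chi_Q$ is a smooth bump equal to $1$ on $2\cdot4^jQ$ and supported in $4^{j+1}Q$.

Now expand $\lambda=\sum_{B'}\lambda_j(Q,B')$. If $\dist(B',B'')>R^{\eps-a_j}$, the cross term has frequencies $\gtrsim R^{p_j+\eps}$ in $x$, so its integral against $\chi_Q$ is negligible. Cauchy--Schwarz for the other terms gives
$$\int\chi_QF[\lambda]\lessapprox\sum_{B'}\int\chi_QF[\lambda_j(Q,B')].$$
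This proves \eqref{step}.

If $a<1/2$, then $J_n\le\JJ(a)$ by construction. If $a=1$, then $J_n\lesssim R\sum_B\mu(Y\cap B)^2\lessapprox R^{-g(1)}\le\JJ(1)$. Together with \eqref{start} and \eqref{step}, this proves the proposition. \qed

\section{Bisector energy estimates}\label{sec:energy}

This section concerns only $Y$. We assume that
$$0<\eta<w\le a<\tfrac12,\qquad a\le\tfrac14(1+2w),\qquad G:=g-w\ge0\ \text{ on }[a,1].$$
A \emph{shape} is a pair $(\alpha,\sigma)$ with $a\le\alpha\le1$ and $\eta\le\sigma\le a$. We write
$$q=\alpha-\sigma,\qquad\rho(\sigma)=\max(0,w-\sigma).$$
Since $g\ge0$ and $g(\alpha)\ge w$, we have $g[q,\alpha]\ge\rho(\sigma)$.

A \emph{$t$-point} is the center of a square of $\DD_t(Y)$. It is \emph{$(\sigma,n)$-good} if that square contains a point of $Y$ with a good direction within angle $\lessapprox R^{-\sigma}$ of $n$. For $t_0\le t$, its \emph{$t_0$-ancestor} is the center of the square of $\DD_{t_0}$ containing it. We write $n_\ell$ for the direction of a line $\ell$, and $d\ell$ for the invariant measure on lines.

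Let $\alpha\le p\le1-\sigma$ and $t=p+\sigma$. Let $M(\ell)$ be the set of pairs $(y,y')$ of $(\sigma,n_\ell)$-good $t$-points with
$$|z|\lessapprox R^{-\alpha},\qquad\dist(\bar y,\ell)\lessapprox R^{-p},\qquad|z\cdot n_\ell|\lessapprox R^{-t}.$$
Such pairs are nearly symmetric about $\ell$. A second pair is denoted $(y_*,y_*')$, with midpoint $\bar y_*$ and difference $z_*$. Define the energy exponent $e=e(\alpha,\sigma,p)$ by
\begin{equation}\label{defe}
R^{e-2w}=R^{2p+2t-4f(t)}\int\#\{(y,y'),(y_*,y_*')\in M(\ell):|\bar y-\bar y_*|\lessapprox R^{-q}\}\,d\ell .
\end{equation}

For $\alpha\le t\le1$, a \emph{$t$-trapezoid} of shape $(\alpha,\sigma)$ is a quadruple of $t$-points with
$$|z|,|z_*|\lessapprox R^{-\alpha},\qquad|\bar y-\bar y_*|\approx R^{-q},\qquad|z\cdot n|,|z_*\cdot n|\lessapprox R^{-t}.$$
Here $n$ is the direction of $\bar y-\bar y_*$, and all four points are required to be $(\sigma,n)$-good. Define $\phi=\phi(\alpha,\sigma,t)$ by
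$$R^{\phi-2w}=R^{2t+q-4f(t)}\,\#\{t\text{-trapezoids}\}.$$

We write $A\preceq B$ for $A\le B+C\eps$. The definitions of $e$ and $\phi$ contain implicit constants. Each inequality below holds for any choice of these on its left side, with suitably larger ones on its right side. We chain only $O(1/\eta)$ inequalities, so all constants remain independent of $\eps$, and we take $\eps$ much smaller than $\eta$. When the shape is fixed we write $e(p)$, $\phi(t)$ and $\rho$.

\begin{theorem}\label{energy}
With $e_0$ as in \eqref{crit}, we have $e(a,a,1-a)\preceq e_0+\eta$.
\end{theorem}

\subsection{Counting trapezoids}

\begin{lemma}\label{trivial}
Let $\alpha\le\alpha'\le p$ and $0\le\sigma'\le\sigma$. The part of \eqref{defe} with $|z_*|\lessapprox R^{-\alpha'}$ and $|\bar y-\bar y_*|\lessapprox R^{\sigma'-\alpha'}$ has energy exponent
$$\preceq p-\alpha'-\rho(\sigma')-G[p,t].$$
\end{lemma}

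\begin{proof}
A pair with $|z|+R^{-t}\approx R^{-\beta}$ lies in $M(\ell)$ for a set of lines of measure $\lessapprox R^{\beta-p-t}$. Thus
$$\int\#M(\ell)\,d\ell\lessapprox\max_{\alpha\le\beta\le t}R^{2f(t)-f(\beta)+\beta-p-t}\le R^{2f(t)-p-t-w}.$$
Given $\ell,y,y'$, the point $y_*$ lies in an $R^{\sigma'-\alpha'}\times R^{-\alpha'}$ rectangle along $\ell$, up to factors $\lessapprox1$. By Lemma \ref{good}(b) it has $\lessapprox R^{f(t)-\alpha'-\rho(\sigma')}$ choices. Then $y_*'$ lies in an $R^{-p}\times R^{-t}$ rectangle around the mirror image of $y_*$, and has $\lessapprox R^{g(t)-g[p,t]}$ choices. Multiply these three bounds.
\end{proof}

\begin{lemma}\label{trap}
For a fixed shape:
\begin{enumerate}
\item[(a)] $\phi(\alpha)\preceq-\rho-2G(\alpha)$;
\item[(b)] $\phi(t_2)\preceq\phi(t_1)+2(G(t_1)-G[t_1,t_2])$ if $t_1\le t_2\le t_1+\sigma$;
\item[(c)] $\phi(p+\sigma)\preceq e(p)$;
\item[(d)] $\phi(t)\preceq\max\{-\rho,\ t-\alpha-w-G(t)\}$.
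\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are $\lessapprox R^{2f(\alpha)-f(q)}$ choices of $y,y_*$, and then $\lessapprox1$ choices of $y',y_*'$. Now use $g(q)\ge\rho$.

(b) Pass from a $t_2$-trapezoid to its $t_1$-ancestors. The new axis $n_1$ differs from the old one by an angle $\lessapprox R^{q-t_1}\le R^{-\sigma}$, so the ancestors form a $t_1$-trapezoid. Also, the original points satisfy
$$|z\cdot n_1|,\ |z_*\cdot n_1|\lessapprox R^{-t_2}+R^{-\alpha+q-t_1}\lesssim R^{-t_2}.$$
Given the ancestors, $y$ and $y_*$ have $\lessapprox R^{f(t_2)-f(t_1)}$ choices each. Each of $y',y_*'$ is then confined to an $R^{-t_1}\times R^{-t_2}$ rectangle, and has $\lessapprox R^{g(t_2)-g[t_1,t_2]}$ choices. This gives (b).

(c) The lines passing within $R^{-p}$ of both midpoints of a $(p+\sigma)$-trapezoid have measure $\approx R^{q-2p}$. Both pairs lie in $M(\ell)$ for each such line.

(d) Starting from $r=t$, move to a minimum point of $G$ on $[\max(\alpha,r-\sigma),r]$, and repeat as long as this strictly decreases $G$. Two consecutive moves cover more than $\sigma$, so we stop at some $r$ after $O(1/\eta)$ moves. By (b), $\phi(t)\preceq\phi(r)$.

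If $r\le\alpha+\sigma$, then (a) and (b) give $\phi(r)\preceq-\rho$. Otherwise $G(r)=G[r-\sigma,r]$, and (c) and Lemma \ref{trivial} give
$$\phi(r)\preceq r-\sigma-\alpha-\rho-G(r)\le r-G(r)-\alpha-w .$$
The function $r-G(r)$ is nondecreasing, so (d) follows.
\end{proof}

\begin{lemma}\label{reduce}
Let $t=p+\sigma$. For $\alpha\le\alpha'\le p$ and $\eta\le\sigma'\le\sigma$, put
$$V(\alpha',\sigma')=\inf_{p\le t_0\le p+\sigma'}\big(\phi(\alpha',\sigma',t_0)+2G(t_0)-G[t_0,p+\sigma']-G[t_0,t]\big).$$
Then
$$e(\alpha,\sigma,p)\preceq\max\Big\{-\rho(\sigma),\ p-\alpha-w+\eta-G[p,t],\ \sup_{\alpha',\sigma'}V(\alpha',\sigma')\Big\}.$$
In particular, if $G(p)=G[p,t]$, then
\begin{equation}\label{record}
e(\alpha,\sigma,p)\preceq\max\{-\rho(\sigma),\ p-\alpha-w+\eta-G(p)\}.
\end{equation}
\end{lemma}

\begin{proof}
The quadruples with $|\bar y-\bar y_*|\le R^{\eta-\alpha}$ give the second term, by Lemma \ref{trivial}. Sort the others dyadically so that $|\bar y-\bar y_*|\approx R^{-q'}$ with $q\le q'\le\alpha-\eta$, and
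$$\max(|z|,|z_*|,R^{-q'-\sigma})\approx R^{-\alpha'},\qquad\alpha\le\alpha'\le q'+\sigma .$$
If $\alpha'>p$, then Lemma \ref{trivial}, applied with $(p,\sigma)$ in place of $(\alpha',\sigma')$, gives the first term.

Otherwise put $\sigma'=\alpha'-q'\in[\eta,\sigma]$ and $t'=p+\sigma'$, and let $t_0\in[p,t']$. The axis $n$ of the $t_0$-ancestors is within $\lessapprox R^{q'-p}\le R^{-\sigma'}$ of $n_\ell$. Hence $|z\cdot n|,|z_*\cdot n|\lessapprox R^{-t'}$, and the ancestors form a $t_0$-trapezoid of shape $(\alpha',\sigma')$. Fix this trapezoid. By symmetry we may assume $|z|\ge|z_*|$. We count as follows, up to factors $\lessapprox1$.

The points $y,y_*$ have $R^{2f(t)-2f(t_0)}$ choices. Then $y'$ lies in an $R^{-t_0}\times R^{-t'}$ rectangle, and has $R^{f(t)-t'-g[t_0,t']}$ choices. The possible lines $\ell$ have measure at most $R^{q'-2p+t'-t}$. If $\sigma'=\sigma$, this holds because both midpoints are known to within $R^{-p}$. If $\sigma'<\sigma$, then $|z|\approx R^{-\alpha'}$, and the pair $(y,y')$ alone confines $\ell$ to a set of measure $R^{\alpha'-p-t}$, which is the same number. Finally, given $\ell$, the point $y_*'$ has $R^{f(t)-t-g[t_0,t]}$ choices.

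Multiplying and normalizing gives the expression in the definition of $V$. To obtain \eqref{record}, take $t_0=p$ and use Lemma \ref{trap}(d).
\end{proof}

\subsection{High frequencies}

\begin{lemma}\label{high}
Let $\alpha\le p_1\le p_2\le1-\sigma$ and $\gamma=G[p_1,p_2+\sigma]$. Then
$$e(p_2)\preceq\max\{e(p_1),\ p_2-\alpha+\sigma-w-2\gamma,\ p_2-\alpha-w-\gamma,\ \sigma-w-\gamma\}.$$
\end{lemma}

\begin{proof}
Put $t_i=p_i+\sigma$, and give each $t_2$-point the mass $R^{-f(t_2)}$. For $r\le t_2$, each square of $\DD_r$ then has mass $\lessapprox R^{-f(r)}$.

\emph{Localization.} In each of $O(R^\sigma)$ equally spaced directions, cover the plane with bounded overlap by boxes $U$ of width $\approx R^{-\alpha}$ and length $\approx R^{-q}$. We can arrange that each quadruple counted in \eqref{defe} lies in a box whose axis is within $R^{-\sigma}/2$ of $n_\ell$. Cover each $U$ with bounded overlap by a column of $\lessapprox R^\sigma$ squares $S$ of side $\approx R^{-\alpha}$, so that each relevant pair lies in one square. Let $\lambda_S$ be the measure carried by the points of $S$ that are $(\sigma,n)$-good for the axis $n$ of $U$. Then
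\begin{equation}\label{mass}
\|\lambda_S\|\lessapprox R^{-\alpha-w},\qquad\sum_U\sum_S\|\lambda_S\|\lessapprox R^\sigma .
\end{equation}

Use coordinates in which $U$ is vertical, and write lines as $x_1+mx_2=s$. Choose nonnegative Schwartz bumps $\varphi_1,\varphi_2$, with Fourier supports in $[-R^{p_2},R^{p_2}]$ and $[-R^{t_2},R^{t_2}]$, that majorize $R^{p_2}$ and $R^{t_2}$ times the indicators of the last two conditions defining $M(\ell)$. Their integrals can be taken $\lessapprox1$. Let $\chi\ge1_{[-1,1]}$ be Schwartz with compactly supported Fourier transform. Put
$$b_S(m,s)=\chi(R^\sigma m)\iint\varphi_1(s-\bar y_1-m\bar y_2)\,\varphi_2(mz_1-z_2)\,d\lambda_S(y)\,d\lambda_S(y').$$
Then $R^{e(p_2)-2w}\lessapprox\sum_U\|\sum_Sb_S\|_2^2$. The range $|m|>R^{\eps-\sigma}$ is negligible throughout. The Fourier transform of $b_S$ in $s$ is
\begin{equation}\label{FT}
\chi(R^\sigma m)\int\hat\varphi_1(\tau)\hat\varphi_2(\xi)\,\hat\lambda_S(\zeta_+)\hat\lambda_S(\zeta_-)\,d\xi,\qquad\zeta_\pm=\frac\tau2(1,m)\pm\xi(-m,1).
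\end{equation}

\emph{Decomposition.} Split the multiplier in \eqref{FT} using smooth dyadic product cutoffs. The piece with $|\tau|\lesssim R^{p_1}$ and $|\xi|\lesssim R^{t_1}$ replaces $\varphi_1,\varphi_2$ by bumps at the scales $R^{-p_1},R^{-t_1}$. Taking absolute values and passing to $t_1$-ancestors shows that it contributes $\lessapprox R^{e(p_1)-2w}$.

There are $O(\log^2R)$ other pieces. Each has parameters $p\in[p_1,p_2]$ and $j\in[j_0,\sigma]$, where $j_0=\max(0,\alpha+\sigma-p)$, and is of one of three types:
\begin{enumerate}
\item[(A)] $j=\sigma$, \ $|\tau|\lesssim R^p$, \ $|\xi|\sim R^{p+j}$;
\item[(B)] $|\tau|\sim R^p$, \ $|\xi|\sim R^{p+j}$;
\item[(C)] $j=j_0$, \ $|\tau|\sim R^p$, \ $|\xi|\lesssim R^{p+j}$.
\end{enumerate}
Fix a piece, and let $b_S'$ be the corresponding part of $b_S$. We have
\begin{equation}\label{orth}
\Big\|\sum_Sb_S'\Big\|_2^2\lessapprox R^j\sum_S\|b_S'\|_2^2 .
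\end{equation}
For type (A) this is Cauchy--Schwarz. For the other types, fix $\tau$. The frequencies in $m$ are $-\tau\bar y_2+\xi z_1+O(R^\sigma)$. Since $j\ge j_0$, they lie within $\lessapprox R^{p+j-\alpha}$ of $-\tau$ times the height of $S$. So each frequency arises from $\lessapprox R^j$ squares, and \eqref{orth} follows from Plancherel.

By Lemma \ref{good}(b), every axis-parallel $R^{-p}\times R^{-p-j}$ rectangle has
\begin{equation}\label{cell}
\lambda_S\text{-mass}\ \lessapprox R^{-p-j-w-\gamma}.
\end{equation}

\emph{Types (A) and (B).} Here $\zeta_\pm$ lie in an axis-parallel box $\Omega$ with sides $\lessapprox R^p$ and $\lessapprox\Xi$, where $\Xi=R^{p+j}$. Let $A=|\hat\lambda_S|1_\Omega$. Plancherel and \eqref{cell} give $\int A^2\lessapprox R^{p-w-\gamma}\|\lambda_S\|$.

Put $m=\tan\omega$, and rescale $\tau$ and $\xi$ by $\sec\omega\sim1$. If $\tau/2=r\cos\theta$ and $\xi=r\sin\theta$, then $\zeta_\pm=re^{i(\omega\pm\theta)}$. For fixed $\tau$ we have $|d\xi|\sim r\,dr/\Xi$, and for fixed $r$ we have $|d\tau|\sim\Xi\,|d\theta|$. Minkowski's inequality in $r$ therefore gives
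\begin{align*}
\|b_S'\|_2&\lessapprox\int\frac r\Xi\Big(\Xi\iint A(re^{i(\omega+\theta)})^2A(re^{i(\omega-\theta)})^2\,d\theta\,d\omega\Big)^{1/2}dr\\
&\lesssim\Xi^{-1/2}\int_{\RR^2}A^2\lessapprox R^{(p-j)/2-w-\gamma}\|\lambda_S\| .
\end{align*}
By \eqref{mass} and \eqref{orth}, the piece contributes $\lessapprox R^{p-\alpha+\sigma-3w-2\gamma}$. This gives the second term in the lemma.

\emph{Type (C).} The kernel is $\lessapprox R^{2p+j}$. Given $m,s,y$, it is negligible unless $y'$ lies in $\lessapprox1$ rectangles as in \eqref{cell}. Hence $\|b_S'\|_\infty\lessapprox R^{p-\alpha-2w-\gamma}$. Integrating over lines in all directions, a pair contributes $\lessapprox\min(R^{p+j},|z|^{-1})$ times its mass to $\sum_{U,S}\|b_S'\|_1$. Thus
$$\sum_{U,S}\|b_S'\|_1\lessapprox\max_{\alpha\le\beta\le p+j}R^{\beta-f(\beta)}\le R^{-w}.$$
By \eqref{orth}, the piece contributes $\lessapprox R^{j_0+p-\alpha-3w-\gamma}$. Since $j_0+p-\alpha=\max(p-\alpha,\sigma)$, this gives the last two terms.
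\end{proof}

\subsection{Proof of Theorem \ref{energy}}

Put $p=1-a$ and $e_1=\frac23(p-w)$. The assumption $a\le(1+2w)/4$ says that $a-w\le e_1/2$. By Lemma \ref{reduce}, applied to the shape $(a,a)$, it suffices to fix a shape $(\alpha,\sigma)$ with $\alpha\le p$ and show that $V=V(\alpha,\sigma)\preceq e_0+\eta$.

Call $r$ a \emph{record} if $G(r)=G[r,r+\sigma]$. Let $\alpha\le t\le p+\sigma$. Suppose either that $t\le p$ and $(t,p]$ contains no record, or that $t>p$ and $G(t)=G[p,t]$. We claim that
\begin{equation}\label{descend}
V\preceq\phi(t)+2G(t)-G[p,p+\sigma]-G[p,1].
\end{equation}
If $t\ge p$, take $t_0=t$ in the definition of $V$. If $t<p$, first move to $r=\min(p,t+\eps)$. Then, while $r<p$, move to a minimum point of $G$ on $[r,r+\sigma]$. Each of these moves strictly decreases $G$, so two consecutive ones cover more than $\sigma$. By Lemma \ref{trap}(b), each move increases $\phi+2G$ by at most $O(\eps)$. We end at some $t_0\in[p,p+\sigma]$ with $G(t_0)=G[p,t_0]$, which proves \eqref{descend}.

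If $[\alpha,p]$ contains no record, then \eqref{descend} with $t=\alpha$ and Lemma \ref{trap}(a) give $V\preceq0$. Otherwise let $p_1$ be the last record in $[\alpha,p]$, and put
$$p_*=\min(p,\ w+e_1+a-\sigma),\qquad p_2=\max(p_1,p_*),\qquad\gamma=G[p_1,p_2+\sigma].$$
Let $t$ be the first point of $[p_1,p_2+\sigma]$ with $G(t)=\gamma$. Then \eqref{descend} applies to $t$. Since $p_1$ is a record, either $t=p_1$ or $p_1<t-\sigma\le p_*$. In the first case use Lemma \ref{trap}(d). In the second use Lemma \ref{trap}(c), then Lemma \ref{high} between $p_1$ and $t-\sigma$, and then \eqref{record} at $p_1$. Either way,
\begin{equation}\label{four}
\phi(t)\preceq\max\{-\rho,\ p_2-\alpha-w+\eta-\gamma,\ p_*-\alpha+\sigma-w-2\gamma,\ \sigma-w-\gamma\}.
\end{equation}

By \eqref{descend}, $V\preceq\phi(t)+d+d'$, where $d=\gamma-G[p,p+\sigma]$ and $d'=\gamma-G[p,1]$. Since $G$ is nonnegative and $1$-Lipschitz,
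$$d,d'\le\gamma,\qquad d\le p-p_2,\qquad d'\le p-p_2+a-\sigma .$$
Also $p-p_2\le\max\{0,\ e_1/2-(a-\sigma)\}$. We add $d+d'$ to each term in \eqref{four}.

The first becomes at most $2(p-p_2)+a-\sigma-\rho$. This is at most $e_1$ if $p_2<p$, and at most $a-w\le e_1$ if $p_2=p$. The second becomes at most $p-\alpha-w+\eta\le1-2a-w+\eta$. The third becomes at most $p_*-a+\sigma-w\le e_1$. The fourth becomes at most $a-w+p-p_2\le e_1$. Hence $V\preceq e_0+\eta$. \qed

\section{Proof of Proposition \ref{second}}\label{sec:second}

Put $p_0=1-a$. By \eqref{crit},
$$\tfrac23(1-a-w)<h(p_0)\le h(1-2a)\le1-2a .$$
So $a\le(1+2w)/4$, and Theorem \ref{energy} applies.

Let $p_1$ be the smallest $p\in[a,p_0]$ with $h(p)=h[p-a,p]$. It exists by \eqref{crit}, and $p_1>a$ because $h(a)>h(0)$.

\begin{lemma}\label{pins}
(a) If $p_1\le p\le p_0$, then $h[p-a,p]\ge h(p_0)$.

(b) Let $a\le p<p_1$ and $T\in\TT$. A strip of width $\lessapprox R^{-p}$ making an angle $\lessapprox R^{-a}$ with $T$ has $\nu_T$-measure $\lessapprox R^{-p}$. In particular $\|\nu_T\|\lessapprox R^{-a}$.
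\end{lemma}

\begin{proof}
(a) We have $h(p_1)\le h(p_1-a)\le p_1-a$. If $p_1<p_0-a$, then
$$h(p_0)\le h(p_0-a)\le h(p_1)+p_0-a-p_1\le1-3a\le1-2a-w,$$
contrary to \eqref{crit}. So $p_1\in[p_0-a,p_0]$. It follows that $h\ge h(p_0)$ on $[p_1,p_0]$, and $h\ge h(p_1)\ge h(p_0)$ on $[p_1-a,p_1]$.

(b) Starting from $r=p$, repeatedly move to a minimum point of $h$ on $[\max(0,r-a),r]$. For $0<r<p_1$ this strictly decreases $h$, and we reach $0$ in $O(1/a)$ moves. This gives $0=r_0<\dots<r_k=p$ with $r_{i+1}-r_i\le a$ and $h(r_i)=h[r_i,r_{i+1}]$.

Let $Z$ be the part of $X_T$ within $\lessapprox R^{-p}$ of the strip. By Lemma \ref{good}(b), each square of $\DD_{r_i}(Z)$ contains $\lessapprox R^{h(r_{i+1})-h(r_i)}$ squares of $\DD_{r_{i+1}}(Z)$. So $\#\DD_p(Z)\lessapprox R^{h(p)}$. Each of these squares accounts for $\nu_T$-mass $\lessapprox R^{-p-h(p)}$.
\end{proof}

Fix $\eta>0$ with $\eta<\min(w,p_1-a)$ and $3\eta<h(p_0)-e_0$. Expand $\JJ(a)$ using \eqref{defF}, and sort the pairs dyadically by $|z|\sim R^{p-1}$ with $0\le p\le p_0$. Pairs with $|z|\le R^{-1}$ go in the class $p=0$. This writes $\JJ(a)$ as a sum of $O(\log R)$ terms $S_p$. For $p>0$ the kernel is $O(R)$, and it is negligible unless $x$ is within $R^{\eps-p}$ of the bisector of $y$ and $y'$.

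\subsection*{Close pairs: $p<p_1-\eta$}

Fix a pair. If $p\ge a$, only $\lessapprox1$ tubes containing $y$ contribute, and they make an angle $\lessapprox R^{-a}$ with the bisector. If $p<a$, then $\lessapprox R^{a-p}$ tubes contribute, each of mass $\lessapprox R^{-a}$. In both cases Lemma \ref{pins}(b) shows that the pair has total weight $\lessapprox R^{1-p}$. The pairs in the class have measure $\lessapprox R^{-f(1-p)}$, and $1-p\ge a+\eta$. Therefore
\begin{equation}\label{close}
|S_p|\lessapprox R^{-g(1-p)}\le R^{-g[a+\eta,1]} .
\end{equation}
By hypothesis, $g[a+\eta,1]>w$.

\subsection*{Separated pairs: $p\ge p_1-\eta$}

Now $p-a$ is bounded below by a positive constant. For a given $T$, we may therefore keep only the pairs whose bisector makes an angle $O(R^{-a})$ with $T$. Let $c_T(x)$ be the integral of $\kappa_R(2(\bar y-x)\cdot z)$ over these pairs, so that $S_p=\sum_T\int c_T\,d\nu_T$.

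The Fourier support of $c_T$ lies in a box of size $O(R^p)$ across $T$ and $O(R^{p-a})$ along $T$. Let $\Phi_T$ be an even Schwartz kernel adapted to the dual box, with $\hat\Phi_T=1$ on this support. Then $\int c_T\,d\nu_T=\int c_T\cdot(\nu_T*\Phi_T)$, and $\nu_T*\Phi_T$ has negligible mass outside $2T$. Lemmas \ref{good}(b) and \ref{pins} give
$$\|\nu_T*\Phi_T\|_\infty\lessapprox R^{p-a-h[p-a,p]}\le R^{p-a-h(p_0)+\eta},\qquad\|\nu_T*\Phi_T\|_1\lessapprox R^{-a}.$$
There are $O(R^{2a})$ tubes, so Cauchy--Schwarz yields
\begin{equation}\label{CS}
|S_p|^2\lessapprox R^{p-h(p_0)+\eta}\sum_T\int\chi_T|c_T|^2,
\end{equation}
where $\chi_T$ is a smooth bump adapted to $3T$ and equal to $1$ on $2T$.

Expand $|c_T|^2$, and consider two pairs with bisectors $\ell$ and $\ell_*$. Suppose that the angle between these exceeds $R^{\eps-p}$, and integrate along lines parallel to $\ell$. On such a line the first kernel is constant, the second has frequencies $\gtrsim R^\eps$, and $\chi_T$ is smooth at unit scale. So the integral is negligible. If the angle is smaller, the integral is negligible unless $\ell$ and $\ell_*$ are within $\lessapprox R^{-p}$ of each other, and it is always $O(R^{2-p})$.

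Partition the space of lines into cells $\tau$ of side about $R^{-p}$. Let $\beta(\tau)$ be the $\mu\times\mu$ measure of the pairs that occur in some $c_T$ and have their bisector in $\tau$. Each pair occurs for $O(1)$ tubes, so
\begin{equation}\label{cells}
\sum_T\int\chi_T|c_T|^2\lessapprox R^{2-p}\sum_\tau\beta(\tau)^2 .
\end{equation}

Let $M(\ell)$ be as in the definition of $e(a,a,1-a)$, and put $b(\ell)=R^{2-a-2f(1)}\#M(\ell)$. Here $q=0$, so Theorem \ref{energy} says that
$$\int b^2\,d\ell\lessapprox R^{e_0+\eta-2w}.$$
Take a pair counted by $\beta(\tau)$, and replace its points by the centers of their squares in $\DD_1$. The new pair belongs to $M(\ell)$ whenever $\ell$ passes within $R^{a-1}$ of $\bar y$ and makes an angle at most $R^{-p}$ with the original bisector. These lines have measure about $R^{a-1-p}$, and they lie in a bounded dilate $C\tau$. Hence $\int_{C\tau}b\gtrapprox R^{1-p}\beta(\tau)$. By Cauchy--Schwarz,
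$$R^2\sum_\tau\beta(\tau)^2\lessapprox\int b^2\,d\ell .$$
Combining this with \eqref{CS} and \eqref{cells}, we obtain
$$|S_p|^2\lessapprox R^{e_0-h(p_0)+2\eta-2w}\le R^{-2w-\eta}.$$
Together with \eqref{close}, this proves the proposition with $c_1=\min\{\eta/2,\ g[a+\eta,1]-w\}$. \qed

\section{Proof of Lemma \ref{level}}\label{sec:level}

The argument is related to the total drop estimates in \cite{KS}. Put $k(a)=h(1-a)$. This function is $1$-Lipschitz, with $k(a)\ge v(1-a)$ and $k(1)=0$. From the definition, $\Lambda(a)\le g(a)\le a$, and
\begin{equation}\label{onestep}
\Lambda(a')\le\Lambda(a)+k(a')-k[a,a']\le\Lambda(a)+a'-a\qquad\text{for }a\le a'\le\min(2a,1).
\end{equation}

For $0<w<u$, let $a=a(w)=\sup\{a':\Lambda(a')\le w\}$. Then $a\ge w$. By \eqref{onestep}, $\Lambda(a)\le w$, so $a<1$. Applying \eqref{onestep} just to the right of $a$ gives $\Lambda(a)=w$. On $(a,1]$ we have $g\ge\Lambda>w$.

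For $a<a'\le\min(2a,1)$, \eqref{onestep} now forces $k(a')>k[a,a']$. So on $[a,\min(2a,1)]$ the function $k$ attains its minimum only at $a$. Since $k(1)=0$, we conclude that
$$a<1/2,\qquad k(a)=k[a,2a].$$

It remains to bound $k(a)$ from below. Put
$$\theta=\frac{1+2v}{2+v}\le1,\qquad\Psi(a)=\frac{k(a)-v+\theta a}{1+\theta}.$$
From $k(a)\ge v(1-a)$ we get $\Psi(a)\ge(1-v)a/3$. We claim that
\begin{equation}\label{psi}
\Psi(a(w))\ge w .
\end{equation}

Let $0<w_1<w_2<u$ and $a_i=a(w_i)$. If $a_2\le2a_1$, then \eqref{onestep} and the Lipschitz bound give
$$w_2-w_1\le k(a_2)-k(a_1)\le\Psi(a_2)-\Psi(a_1).$$
If $a_2>2a_1$, then $k(a_1)\le k(2a_1)\le k(a_2)+a_2-2a_1$, and so
$$(1+\theta)(\Psi(a_2)-\Psi(a_1))\ge(2-\theta)\Big(a_1-\frac{1-v}3a_2\Big).$$
In this case either $\Psi(a_2)\ge\Psi(a_1)$, or $\Psi(a_2)\ge(1-v)a_2/3\ge a_1\ge w_1$.

Apply these facts along the values $w_i=iw/N$, $1\le i\le N$. The deficit $(w_i-\Psi(a(w_i)))_+$ starts at most $w/N$. It can increase only when $a(w_i)$ more than doubles, and then by at most $w/N$. There are at most $\log_2(N/w)$ such steps. Letting $N\to\infty$ proves \eqref{psi}.

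By \eqref{uv} we can choose $w\in(0,u)$ with $4w+v>1$ and $7w+3v>2$. Put $a=a(w)$ and $d=a-w\in[0,1/2]$. Then \eqref{psi} reads
$$h(1-a)\ge v+w-\theta d .$$
The right side exceeds $1-3w-2d=1-2a-w$. It exceeds $\frac23(1-a-w)$ exactly when
$$7w+3v-2>\frac{4v-1}{2+v}\,d .$$
This is clear if $v\le1/4$. If $v>1/4$, the right side is at most $v-1/4$, while $w>(1-v)/4$ makes the left side greater than $5v/4-1/4$. This proves \eqref{crit} and the lemma. \qed

\end{document}
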